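\documentclass[11pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\Fb}{\overline{\mathcal F}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\title{Spheres are high dimensional expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Call a closed Riemannian manifold a good rational expander if its boundaries of every dimension have small real fillings. Zung proved that a rational homology 3-sphere with this property has a large amount of torsion homology, and asked whether good expanders exist in higher dimensions. We show that they do, and that from dimension four on, expansion places no restriction on the topology. Every closed oriented manifold of dimension at least 4 has metrics of bounded geometry and arbitrarily large volume whose filling constants are all polylogarithmic in the volume. In dimension at least 5, it also has large metrics of bounded geometry with a uniform spectral gap on forms of all degrees. The same method gives a metric of bounded geometry on $\R^n$, $n\geq 5$, with no zero in its Hodge spectrum.
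\end{abstract}
\maketitle

\section{Introduction}

Which manifolds can be expanders? Let $M$ be a closed, connected, oriented Riemannian $n$-manifold. For $0\le i<n$, the Cheeger constant $h_i(M,p)$ is the largest $h$ such that every $i$-dimensional boundary $z$ has a real filling of $L^p$ norm at most $\norm z_p/h$. For $p=1$ this compares the volume of a cycle with the volume of its filling. For $p=2$, the number
\[
\lambda(M)=\min_i h_i(M,2)^2
\]
is the smallest positive eigenvalue of the Hodge Laplacian on forms of all degrees. To fix the scale, we ask for \emph{1-bounded geometry}: the sectional curvatures lie in $[-1,1]$ and the injectivity radius is at least 1.

In low dimensions, expansion is paid for with topology. A large expanding surface has large genus. Zung \cite{Zung} constructed rational homology 3-spheres for which all the $1/h_i(M,1)$ are polylogarithmic in the volume, and others for which $\lambda(M)$ is bounded below. He also proved that every Riemannian rational homology 3-sphere satisfies
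\begin{equation}\label{eq:zung}
|H_1(M,\Z)|\geq c_m\bigl(h_0(M,1)\,h_1(M,1)\,h_2(M,1)\vol(M)\bigr)^m\qquad\text{for every }m.
\end{equation}
This leaves the following question. Its first half is \cite[Question 7.1]{Zung}, and its second half is the $n$-dimensional form of \cite[Question 1.1]{Zung}.

\begin{question}\label{q:main}
For $n\geq4$, are there $n$-manifolds of bounded geometry and unbounded volume with $1/h_i(M,1)=o(\vol(M)^\varepsilon)$ for all $i$? Can their torsion homology be kept small as well?
\end{question}

Both answers are yes. In fact the underlying manifold can be prescribed.

\begin{theorem}\label{thm:polylog}
Let $M$ be any closed connected oriented smooth manifold of dimension $n\geq4$. There are metrics $g_k$ on $M$ of 1-bounded geometry with $\vol(M,g_k)\to\infty$ and
\[
\frac1{h_i((M,g_k),p)}\leq C\,\bigl(\log\vol(M,g_k)\bigr)^A\qquad(0\le i<n,\ \ 1\le p\le\infty).
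\]
Here $A$ is an absolute constant and $C$ depends only on $M$ and $p$.
\end{theorem}

The bound on the dimension is sharp.

\begin{corollary}
The sphere $S^n$ has metrics of 1-bounded geometry with $\vol\to\infty$ and $1/h_i(S^n,1)\le\vol^{o(1)}$ for all $i$ if and only if $n\geq4$.
\end{corollary}

Indeed, $S^3$ is excluded by \eqref{eq:zung}, $S^2$ by the inequalities of Hersch and Cheeger, and $S^1$ by its diameter. Some logarithm is needed in Theorem~\ref{thm:polylog}, because $1/h_0(M,1)$ is comparable to the diameter. For $p=2$ our second result removes it.

\begin{theorem}\label{thm:gap}
Let $M$ be any closed connected oriented smooth manifold of dimension $n\geq5$. There are metrics $g_k$ on $M$ of 1-bounded geometry with $\vol(M,g_k)\to\infty$ and $\inf_k\lambda(M,g_k)>0$. In dimension 4, there is a sequence of rational homology spheres with these properties.
\end{theorem}

In combinatorial terms, for $n\geq5$ the sphere $S^n$ has arbitrarily large triangulations of bounded degree with a uniform spectral gap in every dimension. The construction also has an infinite version.

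\begin{theorem}\label{thm:Rn}
For $n\geq5$ there is a complete metric of 1-bounded geometry on $\R^n$ such that zero is not in the spectrum of the Hodge Laplacian on $L^2$ forms of any degree.
\end{theorem}

The proof of \eqref{eq:zung} uses that in a 3-manifold, real fillings of integral boundaries are no cheaper than integral fillings. For loops this fails from dimension 4 on, and we exploit the failure. In the mapping cylinder of the double cover of a circle, the target circle is homologous to \emph{half} of the source circle. So real cycles shrink as they move backwards through a telescope of such cylinders, while the topology of the telescope is just that of its last term. We call this \emph{damping}.

Our complexes are telescopes of contractible 2-complexes whose sizes grow geometrically. Zero-dimensional chains are pushed to the large end, where they spread out. The cycles which are hard to fill within their own level are pushed to the small end, and the maps are designed to damp them on the way. We thicken the telescope to a ball and take its boundary.

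\subsection{Earlier work}
Zung's examples are obtained by Dehn surgery from expanding 2-complexes, following work of Abdurrahman--Adve--Giri--Lowe--Zung \cite{AAGLZ} on coexact 1-forms. There, too, a cycle is filled by repeatedly trading it for a smaller one, using the relation between a meridian and a longitude. We borrow this idea. What is new is a way of making the trade that creates no homology. Inequality \eqref{eq:zung} rests on Gromov's filling argument \cite{Gromov}, and Rudd \cite{Rudd} has recently obtained related lower bounds on torsion for 2-complexes.

In higher dimensions, Fr\k{a}czyk--Lowe \cite{FL} and Bader--Sauer \cite{BS} proved expansion and waist inequalities, in a range of dimensions, for certain locally symmetric spaces and for covers of manifolds with Kazhdan fundamental group. The topology of these examples varies with the volume. Passing to covers can never produce large rational homology spheres of even dimension, since it multiplies the Euler characteristic.

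On a fixed manifold, Lackenby and Souto announced triangulations of $S^3$ whose graphs are expanders. If bounded geometry is not required, Colbois--Dodziuk \cite{CD} and Gentile--Pagliara \cite{GP} found metrics of unit volume with large gaps on functions and on $i$-forms, $2\le i\le n-2$, respectively.

Theorem~\ref{thm:Rn} concerns the zero-in-the-spectrum question of Gromov and Lott \cite{Lott}. The counterexamples of Farber--Weinberger \cite{FW} and Higson--Roe--Schick \cite{HRS} are universal covers of closed manifolds and are not contractible. Ours is Euclidean space, without a cocompact group of isometries.

\subsection{Organization of the paper}
Section~\ref{sec:cheeger} reduces the problem to constructing expanding balls. Section~\ref{sec:damping} contains the estimate for telescopes. In Section~\ref{sec:T} we use property (T) to build contractible 3-complexes with a spectral gap, and in Section~\ref{sec:promote} we deduce Theorems~\ref{thm:gap} and~\ref{thm:Rn}. Theorem~\ref{thm:polylog} is proved in Section~\ref{sec:four}, which does not depend on Sections~\ref{sec:T} and~\ref{sec:promote}. Section~\ref{sec:questions} lists some questions.

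\section{Cheeger constants}\label{sec:cheeger}

All chains have real coefficients. On a cell complex we use the $\ell^p$ norm in the basis of cells. On an oriented Riemannian $n$-manifold, an $i$-chain is a smooth $(n-i)$-form with its $L^p$ norm. The constant $h_i(X,p)$ of the introduction is the one denoted $h_{i,\mathrm{exact}}$ in \cite{Zung}. The \emph{reduced} chain complex is the kernel of the augmentation. Subcomplexes and quotients carry the subspace and quotient norms, and direct sums carry the $\ell^p$ sum norm. We always take $\Lambda\geq1$.

\begin{definition}
A normed chain complex is \emph{$\Lambda$-exact} if $\norm\partial\le\Lambda$ and every cycle $z$ has a filling of norm at most $\Lambda\norm z$. Two complexes are \emph{$\Lambda$-equivalent} if they are chain homotopy equivalent by maps and homotopies of norm at most $\Lambda$. A finite cell complex is \emph{$(\Lambda,p)$-acyclic} if its reduced $\ell^p$ chain complex is $\Lambda$-exact.
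\end{definition}

\begin{lemma}\label{lem:alg}
A normed complex $C$ with $\norm\partial\le\Lambda$ is $\poly(\Lambda)$-exact in each of the following cases.
\begin{enumerate}
\item $C$ is $\Lambda$-equivalent to a $\Lambda$-exact complex.
\item $C$ has a closed subcomplex $C'$ such that $C'$ and $C/C'$ are $\Lambda$-exact.
\item $C$ is the cone of a chain isomorphism $\phi$ with $\norm{\phi^{-1}}\le\Lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), send the cycle to the other complex, fill it there, send the filling back and correct it by the homotopy. For (2), fill the cycle in $C/C'$, lift the filling, and fill the error in $C'$. In (3), $\phi^{-1}$ is a chain contraction.
\end{proof}

We use three standard facts. In each, the constants depend only on the dimension and the local geometric bounds, and in (G3) also on $p$.
\begin{enumerate}
\item[(G1)] A manifold of bounded geometry, possibly with a uniformly collared boundary of bounded geometry, has a smooth bilipschitz triangulation of bounded degree \cite{Attie,Bowditch}.
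\item[(G2)] Call a homotopy equivalence \emph{bounded} if both maps and both homotopies are uniformly Lipschitz. A bounded homotopy equivalence between simplicial complexes of bounded degree induces an $O(1)$-equivalence of $\ell^p$ chain complexes. Indeed, simplicial approximation after boundedly many subdivisions gives matrices with bounded row and column sums. The same applies to cell complexes whose cells have boundedly many neighbours and attaching maps of bounded complexity.
\item[(G3)] For a closed manifold of bounded geometry, $1+1/h_i$ is comparable to the same quantity for its triangulation \cite[Proposition 3.2]{Zung}.
\end{enumerate}
So we may work simplicially throughout. A uniform bound on the geometry becomes 1-bounded geometry after rescaling by a constant.

\begin{lemma}\label{lem:boundary}
Let $W$ be a compact oriented triangulated $(n+1)$-manifold of bounded degree, and let $1/p+1/q=1$. If $W$ is $(\Lambda,p)$-acyclic and $(\Lambda,q)$-acyclic, then $\partial W$ is a rational homology sphere with $1/h_i(\partial W,p)\le\poly(\Lambda)$ for $0\le i<n$.
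\end{lemma}
\begin{proof}
By (G2) we may use the cell structure on $(W,\partial W)$ dual to the triangulation. Its relative chain complex is the simplicial cochain complex of $W$. The norm of the best right inverse of an operator on its image, allowing nonlinear inverses, is unchanged by passing to the adjoint. So $(\Lambda,q)$-acyclicity says that every relative cycle $c$ of dimension at most $n$ has a relative filling of norm at most $\Lambda\norm c_p$.

Let $z$ be a reduced $i$-cycle in $\partial W$ with $i<n$. Write $z=\partial c$ in $W$ with $\norm c_p\lesssim\Lambda\norm z_p$. Then $c$ is a relative cycle, so $c=\partial b+c'$ with $c'$ supported in $\partial W$ and $\norm b_p\le\Lambda\norm c_p$. The chain $c'$ is the required filling of $z$.
\end{proof}

The next lemma reduces Theorems~\ref{thm:polylog} and~\ref{thm:gap} to the case of spheres.

\begin{lemma}\label{lem:sum}
Let $M$ be a closed connected oriented triangulated $n$-manifold. Let $S$ be a triangulated $n$-sphere of bounded degree with $1/h_i(S,p)\le\Lambda$ for all $i$. Then the connected sum along an $n$-simplex $\sigma$ satisfies $1/h_i(M\#S,p)\le C(M)\Lambda$ for all $i$.
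\end{lemma}
\begin{proof}
Put $M^\circ=M\setminus\operatorname{int}\sigma$, and let $z$ be an $i$-boundary in $M\#S$. The part of $z$ lying in $S$ has its boundary in $\partial\sigma$, in dimension at most $n-2$. After correcting by a chain in $\partial\sigma$ we get $z=z'+z''$, where $z'$ is a reduced cycle in $S$, $z''$ lies in $M^\circ$, and both have norm $O(\norm z)$.

Fill $z'$ efficiently in $S$ by $c+t\sigma$, where $c$ does not involve $\sigma$ and $t=0$ unless $i=n-1$. Then $z-\partial c$ is a cycle in $M^\circ$ which bounds in $M\#S$. As $M$ is oriented, $H_i(M^\circ)\to H_i(M\#S)$ is injective. So this cycle can be filled in the fixed finite complex $M^\circ$.
\end{proof}

On the Riemannian side, the connected sum changes the metric of the sphere only in one ball of bounded size, so it preserves bounded geometry.

\section{Damping}\label{sec:damping}

A \emph{zigzag} is a sequence of spaces $L_0,\dots,L_T$ together with, for each $t\geq1$, either a \emph{forward} map $L_{t-1}\to L_t$ or a \emph{backward} map $L_t\to L_{t-1}$. Its \emph{telescope} is the union of the mapping cylinders. The telescope of a zigzag of chain complexes $C^t$ is defined in the same way. It is the cone of a map from the sum of the sources of the arrows to $\bigoplus_tC^t$, which sends a chain to the difference between itself and its image.

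\begin{prop}\label{prop:damping}
Let $C^0,\dots,C^T$ be a zigzag of augmented normed complexes, with all differentials and arrows of norm at most $\Lambda$. Let $K^t$ be the reduced complex of $C^t$, and let $w_t$ be the least norm of a 0-chain of augmentation one.

Let $Z^t\subset K^t$ be subcomplexes preserved by the arrows, with $Z^0=0$, on which the forward arrows are isomorphisms. Let $g_t:Z^t\to Z^{t-1}$ be the backward arrow, or the inverse of the forward arrow. Suppose that there are numbers $\alpha_i$ with $\sum_{i\le T}\alpha_i\le\Lambda$ such that, for all $s\le t$,
\begin{enumerate}
\item $K^t/Z^t$ is $\Lambda$-exact;
\item $\norm{g_{s+1}\cdots g_t}\le\alpha_{t-s}$;
\item $w_t\le\alpha_{t-s}w_s$.
\end{enumerate}
Then the reduced complex of the telescope is $\poly(\Lambda)$-exact. If $T=\infty$ and $p=2$, the same holds for the $\ell^2$ completion of the unreduced complex.
\end{prop}
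\begin{proof}
Filter the telescope by the telescopes of the $Z^t$ and of the $K^t$. By Lemma~\ref{lem:alg}(2), it is enough to treat the three successive quotients.

Use the forward arrows to identify their sources with their targets. The telescope of the $Z^t$ then becomes the cone of $1-g$ on $\bigoplus_{t\geq1}Z^t$, where $g=\bigoplus g_t$. By (2), $\norm{g^i}\le\alpha_i$. So $(1-g)^{-1}=\sum g^i$ has norm at most $\Lambda$, and Lemma~\ref{lem:alg}(3) applies.

The telescope of the $K^t/Z^t$ is the cone of a map between two $\Lambda$-exact complexes, so Lemma~\ref{lem:alg}(2) applies.

The telescope of the $C^t/K^t$ is the chain complex of a path. The vertex $t$ has norm $w_t$, and the edge $[t-1,t]$ has norm $w_{t-1}$ or $w_t$. A 0-chain $(x_s)$ with sum zero is filled by giving that edge the coefficient $-\sum_{s<t}x_s$. By (3) and Young's convolution inequality, this filling has norm at most $2\Lambda\norm x$. When $T=\infty$, the same formula fills every $\ell^2$ chain of dimension zero, and there are no nonzero 1-cycles.
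\end{proof}

Apart from a warmup, the spaces $L_t$ will be of the following kind.

\begin{construction}\label{con:L}
Let $F$ be a finite rooted tree. Let $\mathcal S$ be a finite set of \emph{petals}, each acting on $F$ by a simplicial map which fixes the root. For each $s\in\mathcal S$, attach a band $F\times[0,1]$ to $F$ by $(y,0)\sim y$ and $(y,1)\sim s(y)$. Collapse the loops at the root to a point, and call the result $L(F)$.

Before the collapse, the space is a graph of contractible spaces over a rose, so the inclusion of the loops at the root is a homotopy equivalence. Hence $L(F)$ is a contractible 2-complex.

Let $\F$ be the chain complex of $F$ and let $\Fb$ be its quotient by the root. The chain complex of $L(F)$ is the cone of
\[
\delta:\Fb^{\,\mathcal S}\to\F,\qquad\delta\bigl((z_s)_s\bigr)=\sum_s(s-1)z_s.
\]
We always take $Z=\ker\delta$. It consists of 1-chains and 2-chains of $L(F)$ supported on the bands.

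Suppose that to each petal $s$ we assign a word $f(s)$ in the petals. Suppose also that this word can be followed through the bands from $y$ to $s(y)$, continuously in $y\in F$, and staying at the root when $y$ is the root. Then $f$ induces a map $L(F)\to L(F)$ which is the identity on $F$. It therefore preserves $Z$.
\end{construction}

\section{Contractible complexes with a spectral gap}\label{sec:T}

In this section $p=2$. Let $\Gamma=SL_3(\Z)$, and let $\Gamma_a$ be the congruence subgroup of level $2^a$. Thus $\Gamma_0=\Gamma$ and $2\le[\Gamma_a:\Gamma_{a+1}]\le256$. Fix a finite presentation of $\Gamma$ with generating set $\mathcal S$. Let $Y_a$ be the cover of the presentation complex corresponding to $\Gamma_a$, and let $G_a$ be its 1-skeleton.

\begin{lemma}\label{lem:T}
The nonzero singular values of $\partial:C_1(G_a)\to C_0(G_a)$ are bounded below independently of $a$. Moreover, there are words $f(s)$, equal to $s$ in $\Gamma$, such that for every $a$ the induced map on the cycle space $Z_1(G_a)$ is invertible, with $\norm{f^{-1}}\le1/34$.
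\end{lemma}
\begin{proof}
The Laplacian $\partial_1^*\partial_1+\partial_2\partial_2^*$ on $C_1(Y_a)$ is given by one matrix over $\Z\Gamma$, for all $a$. It is well known that its spectrum is bounded below by some $\lambda>0$. Otherwise an ultraproduct $V$ of the representations $\ell^2(\Gamma/\Gamma_a)$ would carry a nonzero harmonic 1-cochain. Then $H^1(\Gamma,V)\neq0$, contrary to property (T) and the Delorme--Guichardet theorem \cite{BHV}. This gives the first assertion, and shows that $\partial_2\partial_2^*\geq\lambda$ on $Z_1(G_a)$.

Fix an integer $\kappa\geq33/\lambda$. In the Cayley complex, let $e_s$ be the edge labelled $s$ at the identity. The chain $\kappa\,\partial_2\partial_2^*e_s$ is a finite integral cycle, so it is represented by a based loop $r_s$. Put $f(s)=r_ss$. On every $C_1(G_a)$ this induces $1+\kappa\,\partial_2\partial_2^*$, which is at least 34 on $Z_1(G_a)$.
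\end{proof}

\subsection{Warmup}
We first apply Proposition~\ref{prop:damping} to the graphs themselves.

\begin{prop}\label{prop:two}
There are arbitrarily large $(O(1),2)$-acyclic 2-complexes of bounded degree.
\end{prop}
\begin{proof}
Take the telescope of
\[
\mathrm{pt}\longleftarrow G_1\xrightarrow{\ f\ }G_1\longleftarrow G_2\xrightarrow{\ f\ }G_2\longleftarrow\cdots\longleftarrow G_k\xrightarrow{\ f\ }G_k,
\]
where the backward maps between graphs are the coverings. Let $Z^t$ be the cycle spaces. Condition (1) is the first assertion of Lemma~\ref{lem:T}. A backward map has norm at most 16, so two consecutive maps $g_t$ have a product of norm less than $1/2$. The number $w_t$ is the inverse square root of the number of vertices. Hence (2) and (3) hold with $\alpha_i=O(2^{-i/4})$.
\end{proof}

\subsection{Removing the torsion}
These complexes have a great deal of torsion homology, coming from the cokernels of $f$ on the integral cycle spaces. We remove it by replacing each graph with a contractible complex, all of whose inefficiency is of the kind that $f$ damps.

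\begin{theorem}\label{thm:three}
There are arbitrarily large contractible $(O(1),2)$-acyclic 3-complexes $X_k$ of bounded degree. There is also an infinite 3-complex $X_\infty$ of bounded degree, properly homotopy equivalent to a ray, whose $\ell^2$ chain complex is exact.
\end{theorem}
\begin{proof}
Let $F_j$ be the coset tree of depth $j$. Its vertices at depth $a\le j$ are the cosets of $\Gamma_a$, and each is joined to the coset of $\Gamma_{a-1}$ containing it. The group $\Gamma$ acts on $F_j$ fixing the root. The map $F_{j+1}\to F_j$ which collapses the last layer of edges is equivariant. Let $X_k$ be the telescope of
\[
L(F_0)\longleftarrow L(F_1)\xrightarrow{\ f\ }L(F_1)\longleftarrow L(F_2)\xrightarrow{\ f\ }\cdots\longleftarrow L(F_k)\xrightarrow{\ f\ }L(F_k),
\]
and let $X_\infty$ be the infinite telescope. The cells have bounded complexity and boundedly many neighbours. Every $L(F_j)$ is compact and contractible, so the projection of the telescope to the interval or the ray is a proper homotopy equivalence.

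We check the hypotheses of Proposition~\ref{prop:damping}. The vertices at depth $a$, and also the edges ending at depth $a$, form a copy of $\Gamma/\Gamma_a$. On each such copy with $a\geq1$, the map $\delta$ is the boundary map of $G_a$. It follows that $Z$ is an orthogonal sum of cycle spaces $Z_1(G_a)$, so $\norm{f^{-1}}\le1/34$ on $Z$. The backward maps have norm at most $\sqrt{257}<17$. The number of vertices of $F_j$ at least doubles with $j$. So (2) and (3) again hold with $\alpha_i=O(2^{-i/4})$. Also $Z^0=0$, since $L(F_0)$ is a point.

For (1), the complex $K/Z$ contains the cone of the isomorphism $\Fb^{\,\mathcal S}/Z\to\im\delta$, whose inverse is bounded by Lemma~\ref{lem:T}. The quotient by this cone is the reduced complex of $\F/\im\delta$. This is the reduced complex of the path $F_j/\Gamma$, in which the cells at depth $a$ have norm $[\Gamma:\Gamma_a]^{-1/2}$. These norms decay geometrically, so the path is $O(1)$-exact by the last paragraph of the proof of Proposition~\ref{prop:damping}. Lemma~\ref{lem:alg} now gives (1).
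\end{proof}

By subdividing and using simplicial mapping cylinders, we may take all the complexes of this section to be simplicial, of the same dimension and of bounded degree. This changes them by a bounded homotopy equivalence.

\section{Promoting complexes to manifolds}\label{sec:promote}

The following lemma is the usual thickening by general position, with attention paid to uniformity. Freedman and Hastings \cite{FH} use a related construction to turn chain complexes into manifolds.

\begin{lemma}\label{lem:thicken}
Let $X$ be a connected simplicial complex of dimension $d\geq1$ and bounded degree, and let $m\geq2d$. Then $X$ embeds in the interior of an oriented $m$-manifold $W$ of bounded geometry so that the inclusion is a bounded homotopy equivalence. Moreover $W\setminus X\cong\partial W\times[0,1)$, with fibres of bounded diameter.
\end{lemma}
\begin{proof}
Colour the vertices with boundedly many colours, so that vertices within distance 10 of each other have different colours. Assign to the colours points of $\R^m$ in general position, and extend linearly to a map $X\to\R^m$. Two intersecting simplices have at most $2d+1\le m+1$ vertices in total. So the map is injective on each closed vertex star. Only finitely many local configurations occur, and all choices below are made using the colours alone.

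Write the image of a simplex $\sigma$ as $\{\ell_1\le0,\dots,\ell_r\le0\}$ with $\ell_i$ affine. Put $\gamma_\sigma=\sum\theta(\ell_i)$, where $\theta$ is smooth, convex, zero on $(-\infty,0]$ and positive elsewhere. Then $\gamma_\sigma$ is convex and vanishes exactly on $\sigma$. Let $U_\sigma=\{\gamma_\sigma<2\varepsilon\}$. Glue $U_\sigma$ to $U_{\sigma'}$ along their intersection in $\R^m$ whenever $\sigma$ meets $\sigma'$ in $X$.

Faces of a simplex which come sufficiently close to a common point do have a common point. So for small $\varepsilon$ the gluing is an equivalence relation, and simplices whose sets $U_\sigma$ share a point also share a point of $X$. The result is an oriented flat manifold $U\supset X$.

Choose a smooth function $\psi$ on $(0,\infty)$ which tends to $\infty$ at $0$, has negative derivative on $(0,\varepsilon)$, and vanishes on $[\varepsilon,\infty)$. Put
\[
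u=\sum_\sigma\psi(\gamma_\sigma)\ \text{ on }U\setminus X,\qquad W=X\cup\{u\geq1\},
\]
where the term for $\sigma$ is extended by zero outside $U_\sigma$. Near any point, the simplices contributing to $u$ have a common point $x$. By convexity, the vector field $\xi(y)=x-y$ satisfies $\xi\gamma_\sigma\le-\gamma_\sigma$ for each of them. Patch these fields by a partition of unity. This shows that $u$ has no critical points in $\{u>0\}$, and that a trajectory from a point of $W$ stays in one set $U_\sigma$ and approaches $X$ at a uniform rate. This gives the product structure. The geometry of $W$ is bounded because there are finitely many local models.

Finally, extend the barycentric coordinates $b_v$ of $X$ to uniformly Lipschitz functions on $W$. On a neighbourhood of $X$ of definite size, normalizing the numbers $\max(b_v-\frac1{2d+2},0)$ defines a Lipschitz map to $X$. It sends a point close to a simplex into that simplex, so it is linearly homotopic to the inclusion. Its restriction to $X$ is linearly homotopic to the identity within $X$. Precomposing with the flow for a bounded time gives a bounded homotopy inverse to $X\to W$.
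\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $n\geq5$, and thicken the complex $X_k$ of Theorem~\ref{thm:three} to a manifold $W_k$ of dimension $n+1$. It is contractible. Since $X_k$ has codimension at least 3, we have $\pi_1(\partial W_k)=\pi_1(W_k\setminus X_k)=1$. A compact contractible smooth manifold of dimension at least 6 with simply connected boundary is diffeomorphic to a ball \cite{Smale}. So $\partial W_k$ is the standard sphere.

Every point of $W_k$ is within bounded distance of the boundary, so $\vol(\partial W_k)\to\infty$. By (G2) and Lemma~\ref{lem:boundary}, all the $h_i(\partial W_k,2)$ are bounded below. Lemma~\ref{lem:sum} and (G3) finish the proof. For $n=4$, thicken the 2-complexes of Proposition~\ref{prop:two} to dimension 5 and apply Lemma~\ref{lem:boundary}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Rn}]
Thicken $X_\infty$ to a manifold $W$ of dimension $n+1$, and put $M=\partial W$. The $\ell^2$ chain complex of $W$ is exact. By the duality used in Lemma~\ref{lem:boundary}, so is that of $(W,M)$, and hence so is that of $M$. By the de Rham theorem for manifolds of bounded geometry \cite{GKS}, the unreduced $L^2$ cohomology of $M$ vanishes in every degree. Equivalently, zero is not in the spectrum \cite{Lott}.

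Since $W$ is properly homotopy equivalent to a ray, $H_*(W,M;\Z)\cong H_c^{n+1-*}(W;\Z)=0$. Paths and discs in $W$ can be pushed off $X_\infty$, and then into $M$, moving points a bounded distance. So $M$, like $W$, is simply connected, one-ended and simply connected at infinity. In particular it is contractible, and Stallings' theorem \cite{Stallings} says that it is diffeomorphic to $\R^n$.
\end{proof}

\section{The 4-sphere}\label{sec:four}

A 3-complex need not have a 5-dimensional thickening. To reach $S^4$, we replace the coset tree by an interval. This section proves the following statement.

\begin{theorem}\label{thm:ball}
For every $k\geq1$ there is a Riemannian manifold $W_k$, diffeomorphic to the 5-ball, which has geometry bounded independently of $k$, satisfies $\vol(\partial W_k)\gtrsim2^k$, and is $(\poly(k),p)$-acyclic for all $1\le p\le\infty$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:polylog}]
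Take $W_k\times D^{n-4}$ and round the corners. The result is an $(n+1)$-ball, boundedly homotopy equivalent to $W_k$. Its boundary has volume $\gtrsim 2^k$. Apply Lemma~\ref{lem:boundary}, Lemma~\ref{lem:sum} and (G3).
\end{proof}

\subsection{Dilations of an interval}
Put $N=2^k$. For $0\le j\le k$, let $F_j$ be the interval $[1,2^j]$, with root $1$ and vertices $v_r=2^{r/N}$ for $0\le r\le jN$. Define
\[
\tau(y)=\max(1,2^{-1/N}y),\qquad\tau_i=\tau^{2^i}\quad(0\le i\le k).
\]
So $\tau$ moves each vertex one step towards the root, and $\tau_k$ is division by two, truncated at the root. The petals will be $s_0,\dots,s_k$, acting by $\tau_0,\dots,\tau_k$, together with $\poly(k)$ further petals which act by the identity. We call these \emph{registers}. Shifts by powers of two were used by Dvir and Shpilka \cite{DS} to make monotone expanders of logarithmic degree. Here they act in a logarithmic coordinate, so that they have a common fixed point.

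The edges of $F_j$ have length less than one, and many are very short. We therefore use a norm which only sees the unit scale. Give a vertex mass one, and give an edge mass equal to its length. For a chain $c$ and an integer $r$, let $\mu_r(c)$ be the total mass of $c$ and of $\partial c$ in $[r,r+1)$. Put
\[
\norm c=\norm{(\mu_r(c))_r}_{\ell^p}.
\]
Choose a coarser subdivision of $F_j$ with edges of length between 1 and 4. Sliding each vertex down to the nearest coarse vertex is an $O(1)$-equivalence between $\F$ and the coarse $\ell^p$ chain complex. These equivalences pass to the cones which define $L(F_j)$ and its telescopes. So in what follows we are computing, up to $O(1)$-equivalence, with the ordinary $\ell^p$ chains of the spaces obtained by cellular approximation at the unit scale.

For $0\le r\le N$, the map $\tau^r$ is 1-Lipschitz and pulls unit intervals back to intervals of bounded length. So $\norm{\tau^r}=O(1)$. Put
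\[
P_l=\tfrac12(1+\tau_l)\quad(0\le l<k),\qquad E=P_0\cdots P_{k-1}=\frac1N\sum_{r<N}\tau^r .
\]
Any product of distinct $P_l$ is an average of such powers of $\tau$, so it has norm $O(1)$. We have
\begin{equation}\label{eq:E}
1-E=\frac12\sum_{l<k}(1-\tau_l)P_0\cdots P_{l-1}.
\end{equation}

\begin{lemma}\label{lem:expand}
Every 1-chain $c$ of $F_j$, and every 0-chain $c$ of augmentation zero, equals $\delta z$ for some $z$ with $\norm z\le\poly(k)\norm c$.
\end{lemma}
\begin{proof}
Write $c\sim c'$ if $c-c'$ has a preimage of this size. By \eqref{eq:E}, $c\sim Ec$.

Suppose that $c$ is a 1-chain. Splitting it into $j$ pieces, each of norm $O(\norm c)$, we may assume that it is supported in $[2^{a-1},2^a]$. Its mass is $O(2^{a(1-1/p)}\norm c)$, and the edges there have length comparable to $2^a/N$. So the absolute values of its coefficients sum to $O(N\beta)$, where $\beta=2^{-a/p}\norm c$.

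The operator $E$ sends an edge to $1/N$ times an interval. Hence the coefficients of $Ec$ are $O(\beta)$, and $\partial Ec$ has total mass $O(\beta)$. The same bounds hold for $\tau_k^rEc$, which is supported in $[1,2^a]$. Thus $\norm{\tau_k^rEc}=O(2^{a/p}\beta)=O(\norm c)$ for every $r$. Since $\tau_k^k$ kills all 1-chains,
\[
Ec=(1-\tau_k)\sum_{r<k}\tau_k^rEc\sim0.
\]

Now suppose that $c$ is a 0-chain. If $j\le1$ then $c\sim\tau_kc=0$. If $j\geq2$, use the petal $s_k$ to double each vertex repeatedly until it lies in $(2^{j-1},2^j]$. Dilating a 0-chain by any factor at least one multiplies its norm by $O(1)$. So this costs $O(k^2)\norm c$, and gives $c\sim c'$ with $\norm{c'}=O(k)\norm c$. Apply $E$ to $c'$, and move the result into $(2^{j-1},2^j]$ in the same way. Each vertex of $c'$ has now been replaced by the uniform probability measure on the $N$ vertices of that interval. As the augmentation is zero, the result is zero.
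\end{proof}

\subsection{Damping the cycles}
Write $ce_i$ for the chain $c\in\Fb$ placed on the petal $s_i$. We use the relators
\[
a_{il}=s_is_ls_i^{-1}s_l^{-1},\qquad b_l=s_l^2s_{l+1}^{-1}.
\]
Both can be followed from any point $y$. The first visits $\tau_iy$, $\tau_i\tau_ly$ and $\tau_ly$, and the second visits $\tau_ly$ and $\tau_{l+1}y$. Note that neither rises above $y$. Sweeping a chain $c$ around them gives the following elements of $Z$:
\[
a_{il}(c)=(1-\tau_l)c\,e_i-(1-\tau_i)c\,e_l,\qquad b_l(c)=(1+\tau_l)c\,e_l-c\,e_{l+1}.
\]

\begin{lemma}\label{lem:relators}
Every element $z=\sum_iz_ie_i$ of $Z$ with no component on the registers satisfies
\begin{equation}\label{eq:relators}
z=\sum_{i\le k,\ l<k}a_{il}\Bigl(\tfrac12P_0\cdots P_{l-1}z_i\Bigr)+\sum_{i\le l<k}b_l\Bigl(2^{-(l-i+1)}\prod_{r\notin[i,l]}P_r\ z_i\Bigr).
\end{equation}
\end{lemma}
\begin{proof}
Since $\sum_i(1-\tau_i)z_i=0$, we have $\sum_ia_{il}(z_i)=(1-\tau_l)z$. By \eqref{eq:E}, the first sum is therefore $z-Ez$. Since $b_l(c/2)=P_lc\,e_l-\frac12c\,e_{l+1}$, the second sum telescopes to $Ez-c'e_k$ for some $c'$. Then $c'e_k\in Z$, so $\tau_kc'=c'$. But $\tau_k$ is nilpotent on $\Fb$, so $c'=0$.
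\end{proof}

The operators in \eqref{eq:relators} are not local and not integral. The registers let us compute them by a sequence of inverses of local maps. An \emph{elementary map} changes one petal, in one of the ways listed below. Here $u$ and $u'$ are distinct registers, $x\neq u$ is a petal, and $\rho$ is one of the relators. Each elementary map induces a self-map of $L(F_j)$ as in Construction~\ref{con:L}, and an automorphism of $Z$.

\begin{center}
\begin{tabular}{ll}
\emph{Elementary map} & \emph{Effect of its inverse on $Z$}\\[2pt]
$u\mapsto u^2$ & halve $z_u$\\
$x\mapsto u^{-1}x$ & add $z_x$ to $z_u$\\
$u'\mapsto s_lu^{-1}s_l^{-1}u'$ & add $\tau_lz_{u'}$ to $z_u$\\
$u\mapsto\rho u$ & subtract $\rho(z_u)$ from $z$
\end{tabular}
\end{center}

\begin{lemma}\label{lem:program}
Fix $\varepsilon>0$. With $\poly(k)$ registers, there is a sequence of $\poly(k)$ of these inverse operations whose composition has norm at most $\varepsilon$ on $Z$, and in which every consecutive block has norm at most $\poly(k)$. The sequence does not depend on $j$ or $p$.
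\end{lemma}
\begin{proof}
Each of the $O(k^2)$ terms of \eqref{eq:relators} has the form $\rho(2^{-h}P_{l_q}\cdots P_{l_1}z_i)$, with $h,q\le k$ and distinct indices $l_e$. Give the term its own registers $u_0,\dots,u_q$. Add $z_i$ to $z_{u_0}$. For $e=1,\dots,q$, add $z_{u_{e-1}}$ and $\tau_{l_e}z_{u_{e-1}}$ to $z_{u_e}$, and then halve $z_{u_e}$. Next halve $z_{u_q}$ a further $h$ times. Once this has been done for all the terms, subtract $\rho(z_{u_q})$ for each of them. Call this sequence $\Phi$.

If the registers start at zero, Lemma~\ref{lem:relators} shows that $\Phi$ leaves zero on all the petals $s_i$. Now run any consecutive block of $\Phi$ on an arbitrary input. At every moment, each register holds a sum of at most $k+2$ terms. Each term is an input component acted on by a nonnegative combination of the $\tau^r$, $r<N$, of total weight at most 2. So the block has norm at most $Q$, for some $Q=\poly(k)$.

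Let $D$ halve every register $\eta$ times. Split an input into its part on the $s_i$ and its part on the registers. In $D\Phi D$, the second part is reduced by the first $D$. The first part is moved into the registers by $\Phi$, and is then reduced by the second $D$. So $\norm{D\Phi D}\le2^{1-\eta}Q$, and it suffices to take $\eta=O(\log(Q/\varepsilon))$.
\end{proof}

Division by two, truncated at the root, gives an equivariant map $F_j\to F_{j-1}$. It induces a map $L(F_j)\to L(F_{j-1})$ of norm $O(1)$. Choose $\varepsilon$ so that $\varepsilon$ times this norm is at most one. Form the zigzag
\begin{equation}\label{eq:zigzag}
L(F_0)\leftarrow L(F_1)\to\cdots\to L(F_1)\leftarrow L(F_2)\to\cdots\to L(F_2)\leftarrow\cdots\to L(F_k).
\end{equation}
Each run of forward maps consists of the elementary maps of Lemma~\ref{lem:program}, ordered so that moving backwards executes the sequence.

\begin{prop}\label{prop:interval}
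The reduced chain complex of the telescope of \eqref{eq:zigzag} is $\poly(k)$-exact, for all $1\le p\le\infty$.
\end{prop}
\begin{proof}
We apply Proposition~\ref{prop:damping}. The length $T$ is $\poly(k)$, so we may take every $\alpha_i$ to be the same polynomial in $k$. By Lemma~\ref{lem:expand}, $K/Z$ is the cone of an isomorphism whose inverse has norm $\poly(k)$. This gives (1). A product $g_{s+1}\cdots g_t$ consists of complete rounds of norm at most one, and at most two partial rounds. This gives (2). On $F_j$ the number $w_t$ is comparable to $2^{-j(1-1/p)}$, which gives (3).
\end{proof}

\subsection{Thickening in dimension five}

\begin{proof}[Proof of Theorem~\ref{thm:ball}]
We thicken each $L(F_j)$ to a 4-ball, and realize the maps of \eqref{eq:zigzag} by embeddings.

\emph{The levels.} Let $m=\poly(k)$ be the number of petals. Let $B$ be a 3-dimensional box of length about $m$ and of bounded width. Inside $B$, take an unknotted handlebody $H$ consisting of a rod $H^0$ and a row of $m$ congruent 1-handles, one for each petal. Define a 4-manifold $V_j$ as the union of
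\[
B\times[-1,0],\qquad H^0\times[0,2^j+1],\qquad(\text{1-handle})\times[0,2^j]\ \text{ for each petal}.
\]
The last two kinds of piece are attached to the first along $H\times\{0\}$. In the last coordinate $y$, the piece for a petal is attached to the rod by the identity at its initial foot. At its terminal foot it is attached by $y\mapsto2^{-2^i/N}y$ for the petal $s_i$, and by the identity for a register. Each piece is a 4-ball attached to the previous ones along a 3-ball, so $V_j$ is a 4-ball. All the dilation factors lie in $[1/2,1]$. Interpolating the product metrics along the handles and rounding the corners therefore gives $V_j$ uniformly bounded geometry.

\emph{The maps.} Insert exchanges of adjacent handles between the elementary maps, so that each elementary map involves at most three consecutive handles. This multiplies the length of the zigzag by $O(m)$. On $L(F_j)$ an exchange is the identity, so Proposition~\ref{prop:interval} is unaffected. Up to translation along the row, there is now a finite list of substitutions, independent of $k$.

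We claim that each substitution is induced by a diffeomorphism $\phi$ of $B$ with the following properties. It is supported near the handles involved, it maps $H^0$ into $H^0$, and it maps each handle into $H$ along the prescribed word.

To see this, write $H=\Pi\times[-1,1]$ with $\Pi$ planar. Draw the new loops in $\Pi$, following the words. Lift them to disjoint ranges of heights above the axis of the rod. Let each loop rise vertically from its base point, descend monotonically through its range of heights, and return along a nearby vertical segment. The resulting graph is unknotted in $B$, since the loops can be shrunk one at a time, starting from the top. So some diffeomorphism of $B$ carries the core graph of $H$ to it. Precompose with a diffeomorphism which shrinks the relevant part of $H$ towards its core. This proves the claim.

Now use $\phi$ in the first three coordinates, and carry $y$ along each word by the gluing dilations. On $B\times[-1,0]$ use $\phi\times\mathrm{id}$. None of our words rises above its starting height, so this defines an embedding $V_j\to V_j$. For a backward map of \eqref{eq:zigzag}, use the embedding $V_{j-1}\to V_j$ which doubles $y$ on $[0,2^{j-1}]$, translates the top unit of the rod, and is the identity on $B\times[-1,0]$. It is a bounded homotopy inverse to division by two.

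After adjusting near the rounded corners and shrinking along a collar, we obtain a sequence of 4-balls $V^0,\dots,V^T$, each smoothly embedded in the interior of the next at a definite distance from its boundary. The embeddings are made from finitely many maps $\phi$ and from dilations by factors in $[1/2,2]$. So they and their inverses have uniformly bounded derivatives.

\emph{The ball.} Put
\[
W_k=\bigcup_tV^t\times[t,t+1],
\]
glued by the embeddings, and round the corners. Interpolating the metrics in the direction of $t$ gives $W_k$ uniformly bounded geometry. It is a chain of 5-balls, each glued to the next along a smooth 4-ball in their boundaries. So it is diffeomorphic to the 5-ball. Its boundary contains $V^T$, which has volume $\gtrsim2^k$.

\emph{The chain complex.} Retract $H$ to its core graph, and collapse the range $0\le y\le1$. Then $V_j$ is boundedly homotopy equivalent to the following variant of $L(F_j)$. The interval $F_j$ is replaced by $F_j\times[1,m]$, and the band of the $r$-th petal is attached to $F_j\times\{r\}$. The box $B$ is accounted for by retracting it to its axis, which collapses the loops at the root. These equivalences commute with the maps up to bounded homotopy. So $W_k$ is boundedly homotopy equivalent to the telescope of these variants.

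Contracting the path $[1,m]$ to a point is a $\poly(m)$-equivalence of chain complexes. It remains one after tensoring with $\F$ and forming the two cones which define the telescope. Together with (G2), this shows that the $\ell^p$ chain complex of $W_k$ is $\poly(k)$-equivalent to the one in Proposition~\ref{prop:interval}. The equivalence respects augmentations, so Lemma~\ref{lem:alg}(1) finishes the proof.
\end{proof}

\section{Questions}\label{sec:questions}

\begin{question}
Does $S^4$ have metrics of 1-bounded geometry and unbounded volume with a uniform spectral gap on all forms?
\end{question}

Theorem~\ref{thm:polylog} gives a gap which is a negative power of $\log\vol$, and Theorem~\ref{thm:gap} gives a uniform gap if torsion is allowed. We have not been able to achieve both at once.

\begin{question}
Can the lower bound for $\lambda(M,g_k)$ in Theorem~\ref{thm:gap} be made to depend only on the dimension? Do Theorems~\ref{thm:polylog} and~\ref{thm:gap} hold for nonorientable manifolds?
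\end{question}

Both restrictions enter only through Lemma~\ref{lem:sum}.

\begin{question}
Can the metric in Theorem~\ref{thm:Rn} be made uniformly contractible?
\end{question}

Gromov's form of the zero-in-the-spectrum conjecture predicts that it cannot; see \cite{Lott}. In our examples, loops of bounded length far out in the telescope contract only by travelling to the root of the coset tree.

\end{document}
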